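\documentclass[10pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[paper=letterpaper,textwidth=5.5in,textheight=8.6in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{^\top}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}
{\large\bfseries Real Varieties with a Semidefinite Quadratic Convex Hull\par}
\end{center}
\begin{center}
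Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
\noindent\textbf{Abstract.}
We classify the irreducible real projective varieties of codimension at
least three whose quadratic convex hull is semidefinite representable.
They are the scrolls over curves of arbitrary genus and the cones over
the Veronese surface. In codimension two only scrolls occur, unless the
Gauss map has rank two, as it does for real \(3\times2\) Stiefel matrices.
Among smooth varieties of sufficiently large dimension, in any
codimension, exactly the quadrics and the scrolls occur. These results
are the counterpart, for semidefinite lifts of arbitrary size, of the
theorem of Blekherman, Smith, and Velasco on sums of squares.

\medskip
\noindent\textbf{Key words.} quadratic convex hull, spectrahedral shadow,
scroll, second fundamental form, matrix Fej\'er--Riesz theorem

\smallskip
\noindent\textbf{MSC codes.} 90C22, 14P10, 14N05, 52A20
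\end{quote}

\section{Introduction}

\subsection{Background and motivation}

The \emph{quadratic convex hull} of a closed semialgebraic set
\(S\subseteq\PP^N(\R)\) is
\[
K(S)=\conv\{\xi\xi\T:\xi\in\R^{N+1},\ \norm{\xi}=1,\ [\xi]\in S\}.
\]
Minimizing a quadratic form over the unit vectors representing \(S\)
amounts to minimizing a linear function over \(K(S)\). We call a convex
set \emph{representable} if it is a linear image of a spectrahedron.
Thus \(K(S)\) is representable when one semidefinite program, with any
finite number of auxiliary variables, is exact for all quadratic
objectives on \(S\). Objectives with linear terms on a compact subset of
\(\R^N\) are covered by the inclusion \(\R^N\subset\PP^N(\R)\).

Few varieties are known to have this property. Quadrics have it by the
S-lemma, rational normal scrolls by the matrix Fej\'er--Riesz theorem, and
the Veronese surface in \(\PP^5\) by Hilbert's theorem on ternary
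quartics. Together with their cones these are the varieties of minimal
degree. Blekherman, Smith, and Velasco \cite{BSV} proved that they are
exactly the irreducible varieties with dense real points on which every
nonnegative quadratic form is a sum of squares of linear forms. This
decides when the first semidefinite relaxation is exact. Stronger
formulations do give further examples. Scheiderer \cite{SchCurves} proved
representability for all curves. Zhou, Chen, and Xia \cite{ZCX} recently
proved it for homogeneous objectives on the Stiefel manifold
\(\St(3,2)\), confirming a conjecture of Dodig, Sto\v{s}i\'c, and Xavier
\cite{DSX}.

The known negative results concern particular families. Scheiderer
\cite{Sch} found the first nonrepresentable convex semialgebraic sets and
settled the Veronese varieties. Fawzi \cite{Fawzi} treated separable
states, and Bettiol, Kummer, and Mendes \cite{BKM} treated Grassmannians.
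Bodirsky, Kummer, and Thom \cite{BKT} gave a sum-of-squares criterion for
polynomials with prescribed monomials. It is observed in \cite{BKM} that
representability is equivalent to minimal degree for Veronese varieties
and Grassmannians, but not for curves. We ask what replaces minimal degree
for an arbitrary variety.

\subsection{Main results}

Throughout, \(X\subseteq\PP^N\) is an irreducible complex projective
variety that is defined over \(\R\), has a smooth real point, and lies in
no hyperplane. Write \(m\ge1\) for its dimension and \(c=N-m\) for its
codimension. Its \emph{Gauss rank} \(r\) is the dimension of the family of
its embedded tangent spaces. If \(X\) is smooth and \(c\ge1\), then
\(r=m\) \cite{Zak}. Let \(X_+\) be the Euclidean closure of the set of
smooth real points of \(X\); it is all of \(X(\R)\) when there are no real
singular points.

We call \(X\) a \emph{scroll} if it is the union of a one-parameter
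algebraic family of linear spaces of dimension \(m-1\). Equivalently,
\(X\) contains infinitely many such spaces. The parameter curve may have
any genus, and every curve is a scroll. The Veronese surface counts as a
cone over itself. A closed semialgebraic set \(S\subseteq\PP^N(\R)\) is
\emph{modeled on} \(X\) if it agrees with \(X(\R)\) near some smooth real
point of \(X\). Every closed semialgebraic subset of \(X(\R)\) that is
Zariski dense in \(X\) has this property.

\begin{theorem}[Classification]\label{thm:main}
Suppose that \(c\ge3\), or that \(c=2\) and \(r\ne2\). The following are
equivalent.
\begin{enumerate}
\item[(i)] \(K(X_+)\) is representable.
\item[(ii)] \(K(S)\) is representable for some set \(S\) modeled on \(X\).
\item[(iii)] \(X\) is a scroll or a cone over the Veronese surface.
\end{enumerate}
\end{theorem}

There is no hypothesis on the degree, the equations, or the singularities
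of \(X\). By (ii), adding inequality constraints cannot restore
representability unless it lowers the dimension.

The restriction in codimension two cannot be dropped. The variety
associated with \(\St(3,2)\) is
\(\{\norm a^2=\norm b^2,\ a\T b=0\}\subset\PP^5\). In the coordinates
\(a\pm ib\) it is the join of two conics in disjoint planes. It has
\(c=r=2\) and is not a scroll, and its hull is representable by
\cite{ZCX}.

For hypersurfaces we obtain a converse of the S-lemma.

\begin{theorem}[Hypersurfaces]\label{thm:hyp}
There is an absolute constant \(m_0\ge3\) with the following property.
Let \(c=1\), and let \(S\) be modeled on \(X\). Suppose that either
\begin{enumerate}
\item[(a)] \(r\ge3\), and \(S\) agrees with \(X(\R)\) near a smooth point
at which the second fundamental form is indefinite; or
\item[(b)] \(X\) is smooth as a complex variety and \(m\ge m_0\).
\end{enumerate}
If \(K(S)\) is representable, then \(X\) is a quadric.
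\end{theorem}

\begin{corollary}[Smooth varieties]\label{cor:smooth}
Let \(X\) be smooth, with \(m\ge m_0\), or with \(m\ge3\) and \(c\ge2\).
Then \(K(X(\R))\) is representable if and only if \(X\) is a quadric or a
scroll.
\end{corollary}

\begin{corollary}[Compact manifolds]\label{cor:compact}
Let \(S\subset\R^N\) be a compact connected semialgebraic analytic
submanifold, without boundary, of dimension at least three. If
\(\conv\{(z,zz\T):z\in S\}\) is representable, then \(S\) is the boundary
of a convex body in its affine span.
\end{corollary}

Corollary~\ref{cor:compact} excludes, for example, the groups
\(\mathrm{SO}(n)\) with \(n\ge3\) and the manifolds \(\St(n,k)\) with
\(2\le k<n\). In particular, the theorem of \cite{ZCX} has no extension to
objectives with linear terms. Theorem~\ref{thm:main} also contains the
results of \cite{Sch,BKM} on Veronese varieties and Grassmannians.

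\subsection{Proof outline}

For a scroll, a trace form converts nonnegativity into finitely many
matrix polynomial inequalities in one variable. The matrix
Fej\'er--Riesz theorem, which also underlies \cite{ZCX}, then gives a
representation.

For the converse, we begin as in \cite{Sch,Fawzi}: a representation
yields sums of squares of finitely many semialgebraic functions, and these
functions are analytic near a general point. We show that such
certificates pass to every linear section through that point, including
the singular ones. This excludes cusps, real tacnodes, and certain triple
points in those sections. Their absence imposes differential equations on
\(X\), which we integrate by methods of projective differential geometry
going back to C.~Segre \cite{Segre} and to Griffiths and Harris \cite{GH}.
Convex hypersurfaces have no such sections and require a separate
argument.

Section~2 proves Theorem~\ref{thm:main}. Section~3 proves
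Theorem~\ref{thm:hyp} and the corollaries. Section~4 lists the cases that
remain undecided.

\section{Proof of Theorem~\ref{thm:main}}

Representability is preserved by linear images and preimages, finite
intersections, conic hulls, and duality \cite{NP}. Hence \(K(S)\) is
representable exactly when the cone \(P(S)\) of quadratic forms
nonnegative on \(S\) is. We use semialgebraic choice, and the fact that a
semialgebraic function on an open set is analytic on a dense open subset
\cite{BCR}. We also use the following classical facts about irreducible
complex varieties.
\begin{enumerate}
\item[(F1)] A general fiber of the Gauss map is dense in a linear space of
dimension \(m-r\) \cite{GH,Zak}.
\item[(F2)] A nondegenerate variety of degree \(c+1\) is a quadric, a
possibly singular rational normal scroll, or a cone over the Veronese
surface (del Pezzo and Bertini; see \cite{EH}).
\item[(F3)] If the tangent planes at two general points of a nondegenerate
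surface in \(\PP^5\) lie in a hyperplane, then the surface is a cone or
the Veronese surface (Terracini and Severi; see \cite{Russo}).
\item[(F4)] A surface in \(\PP^3\) containing two lines through its
general point is a plane or a quadric.
\end{enumerate}

Near a smooth real point, choose affine coordinates
\(z=(x,y)\in\R^m\times\R^c\) in which \(X(\R)\) is the graph
\[
M=\{(x,F(x)):x\in U\}
\]
of a semialgebraic analytic map. To \emph{shrink} \(U\) is to replace it
by a nonempty connected semialgebraic open subset; \(M\) stays Zariski
dense in \(X\). Put
\[
B=D^2F(x),\qquad C=D^3F(x),\qquad W=\{B_\eta:\eta\in(\R^c)^*\},
\]
where \(B_\eta=\eta\circ B\) and \(C_\eta=\eta\circ C\). We identify
symmetric multilinear forms with homogeneous polynomials. The map \(B\) is
the second fundamental form, and \(\{v:B(v,\cdot)=0\}\) is the kernel of
the differential of the Gauss map. After shrinking \(U\), this kernel has
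codimension \(r\) everywhere and \(d=\dim W\) is constant.

To \emph{center} the coordinates at \(p\in M\), translate \(x\) and
subtract an affine function of \(x\) from \(y\), so that \(p=0\) and
\(DF(0)=0\). This does not change \(B\) or \(C\).

\begin{lemma}[Third derivatives]\label{lem:third}
If \(d<c\), then after shrinking \(U\) there is, at every point, a
covector \(\eta\) with
\[
B_\eta=0,\qquad C_\eta\ne0,\qquad
C_\eta(u,\cdot,\cdot)\in W\quad(u\in\R^m).
\]
In particular, \(c\ge2\) and \(r\ge2\) imply \(d\ge2\).
\end{lemma}

\begin{proof}
The covectors with \(B_\eta=0\) form a vector bundle of rank \(c-d>0\).
For a local section \(\eta(x)\), differentiation gives
\(C_\eta(u,\cdot,\cdot)=-B_{\partial_u\eta}\in W\). If \(C_\eta\) always
vanished, the bundle would be stable under differentiation and hence
constant. Then \(\eta\circ F\) would be affine for a constant
\(\eta\ne0\), and \(X\) would lie in a hyperplane. So \(C_\eta\ne0\) for
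some section on some open set.

If \(d=1<c\), the first partial derivatives of \(C_\eta\) span the line
\(W\). Hence \(C_\eta\) is a multiple of the cube of a linear form \(l\),
so \(W=\R l^2\) and \(r=1\). If \(d=0\), then \(r=0\).
\end{proof}

\subsection{Scrolls via matrix Fej\'er--Riesz}

\begin{theorem*}[Matrix Fej\'er--Riesz; see \cite{DR}]
A Hermitian matrix trigonometric polynomial of degree at most \(e\) that
is positive semidefinite for all \(\theta\) equals
\(R(e^{i\theta})^*R(e^{i\theta})\) for a matrix polynomial \(R\) of degree
at most \(e\).
\end{theorem*}

Such trigonometric polynomials therefore form a linear image of a
Hermitian positive semidefinite cone. Substituting
\(s=\delta\cos\theta\) shows that the real symmetric matrix polynomials of
given size and bounded degree that are positive semidefinite on
\([-\delta,\delta]\) form a representable cone.

The next lemma proves (iii)\(\Rightarrow\)(i). Its case \(m=1\) is due to
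Scheiderer \cite{SchCurves}. The use of a trace form to test signs on a
finite fiber goes back to Hermite.

\begin{lemma}[Representable hulls]\label{lem:positive}
If \(X\) is a quadric, a cone over the Veronese surface, or a scroll, then
\(K(X_+)\) is representable.
\end{lemma}

\begin{proof}
Suppose first that \(X\) is \(\PP^N\), a quadric, or a cone over the
Veronese surface. Its singular locus is its vertex, and joining a vertex
point to a smooth real point shows that \(X_+=X(\R)\). By \cite{BSV},
\(P(X_+)\) consists of the sums of squares plus the forms vanishing on
\(X\), so it is representable. Let \(X\) be any other scroll.

\emph{Step 1: The real rulings.}
A general point of \(X\) lies on only one \((m-1)\)-plane contained in
\(X\). Otherwise every form in \(W\) would vanish on two distinct complex
hyperplanes, so that either \(d=0\), or \(d=1\) and \(r=2\). In the first
case \(X=\PP^N\). In the second, \(c=1\) by Lemma~\ref{lem:third}, and
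(F4) applied to a general surface section shows that \(X\) is a quadric.

It follows that an irreducible curve of rulings in the Grassmannian equals
its complex conjugate. Let \(\mathcal C\) be its normalization, a smooth
projective real curve, and let \(L_t\) be the ruling at
\(t\in\mathcal C\). The projective bundle with fibers \(L_t\) is smooth
and maps birationally onto \(X\). Its real locus is compact, and the real
points of any nonempty Zariski open subset are dense in that locus.
Therefore
\begin{equation}\label{eq:rulings}
X_+=\bigcup_{t\in\mathcal C(\R)}L_t(\R).
\end{equation}
Choose \(g_1,\dots,g_m\in\R(\mathcal C)^{N+1}\) spanning the generic
ruling. For a real symmetric matrix \(A\), put
\(G_A=(g_i\T Ag_j)_{i,j}\). Outside a finite set of points \(t\)
independent of \(A\), the form \(A\) is nonnegative on \(L_t(\R)\) exactly
when \(G_A(t)\succeq0\).

\emph{Step 2: Reduction to an interval.}
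Fix \(t_0\in\mathcal C(\R)\). Choose \(k\) distinct real points, including
\(t_0\), with \(k\) larger than twice the genus. By Riemann--Roch, some
real rational function has simple poles at these points and no other
poles. Its reciprocal \(\pi:\mathcal C\to\PP^1\) has degree \(k\), and its
fiber over \(0\) consists of \(k\) distinct real points. The same holds
for all fibers over a small interval \(J=[-\delta,\delta]\), and
\(\pi^{-1}(J)\) is a neighborhood of \(t_0\) in \(\mathcal C(\R)\).

Let \(b=(b_1,\dots,b_k)\T\) be a basis of \(\R(\mathcal C)\) over
\(\R(\pi)\), and set
\[
H_A(s)=\sum_{t\in\pi^{-1}(s)}b(t)b(t)\T\otimes G_A(t).
\]
The entries of \(H_A\) are field traces, hence rational functions of
\(s\), and they are linear in \(A\). Multiplying by the square of a common
denominator makes \(H_A\) a matrix polynomial of bounded degree. For all
but finitely many \(s\in J\), the \(k\) vectors \(b(t)\) are linearly
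independent, so \(H_A(s)\) is congruent to \(\bigoplus_tG_A(t)\). By
continuity,
\[
A\ge0\text{ on }L_t(\R)\text{ for all }t\in\pi^{-1}(J)
\iff H_A(s)\succeq0\text{ for all }s\in J.
\]
This condition on \(A\) is representable. Finitely many such sets
\(\pi^{-1}(J)\) cover \(\mathcal C(\R)\), so \eqref{eq:rulings} expresses
\(P(X_+)\) as a finite intersection of representable cones.
\end{proof}

\subsection{Singular linear sections}\label{sec:sections}

From now on, \(K(S)\) is representable and \(S\) agrees with \(M\) near
each point of \(M\). Step~1 of the next proof is the factorization
argument of \cite{GPT}, in the semialgebraic form of \cite{Sch,Fawzi}.
For a related extension of nonnegative forms from curves to an ambient
variety, see \cite{Stubborn}.

\begin{lemma}[Certificates on sections]\label{lem:sos}
After shrinking \(U\), there is a finite-dimensional space \(V\) of
functions on \(S\cap\R^N\), analytic on \(M\), with the following
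property. Let \(\Lambda\subseteq\R^N\) be an affine subspace, and let
\(q\) be a strictly convex quadratic polynomial on \(\Lambda\) that is
nonnegative on \(S\cap\Lambda\). Then \(q\) agrees on \(S\cap\Lambda\)
with a sum of squares of elements of \(V\).

If moreover \(q(p)=0\) for some \(p\in M\cap\Lambda\), then, in
coordinates centered at \(p\),
\begin{equation}\label{eq:sigma}
q=\sigma(x)+O(\norm x^3)\quad\text{on }M\cap\Lambda
\end{equation}
for a positive semidefinite quadratic form \(\sigma\) on \(\R^m\).
\end{lemma}

\begin{proof}
\emph{Step 1: The space \(V\).}
Write \(K(S)\) as a linear image of \(\{w:A(w)\succeq0\}\). Restricting to
the affine hull and removing a common kernel, we may assume that the
affine pencil \(A\) is strictly feasible. By semidefinite duality, a
linear function nonnegative on \(K(S)\) pulls back to
\(\langle G,A(w)\rangle+g\) with \(G\succeq0\) and \(g\ge0\). For
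\(z\in S\cap\R^N\), let \(\nu(z)=(1+\norm z^2)^{1/2}\) and
\(\xi=(1;z)/\nu(z)\), and choose semialgebraically a feasible \(w(z)\)
over \(\xi\xi\T\). Let \(V\) be spanned by \(\nu\) and the entries of
\(\nu A(w)^{1/2}\). Every quadratic polynomial whose homogenization lies
in \(P(S)\) is then a sum of squares from \(V\). Shrink \(U\) so that the
elements of \(V\) are analytic on \(M\).

\emph{Step 2: Passage to \(\Lambda\).}
Extend \(q\) to a strictly convex quadratic polynomial on \(\R^N\). For
\(\varepsilon>0\), the set \(\{z\in S\cap\R^N:q(z)+\varepsilon\le0\}\) is
compact and misses \(\Lambda\). Hence, for large \(R\), the polynomial
\(q+\varepsilon+R\operatorname{dist}(\cdot,\Lambda)^2\) is nonnegative on
\(S\cap\R^N\), and its homogenization is positive at infinity. Thus
\(q+\varepsilon\) is a sum of squares from \(V\) on \(S\cap\Lambda\).

These sums of squares form a closed cone of functions on
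\(S\cap\Lambda\). Indeed, with respect to a basis of
\(V|_{S\cap\Lambda}\), no nonzero positive semidefinite Gram matrix
represents the zero function. Letting \(\varepsilon\to0\) gives
\(q=\sum_jh_j^2\) on \(S\cap\Lambda\), with \(h_j\in V\). If \(q(p)=0\),
each \(h_j\) vanishes at \(p\), and \eqref{eq:sigma} holds with \(\sigma\)
the sum of the squares of their differentials.
\end{proof}

The set \(M\) does not depend on \(\Lambda\), so we may choose \(\Lambda\)
to make \(M\cap\Lambda\) singular at any prescribed point. That curve
singularities obstruct sums of squares is well known \cite{SchSing}. The
next three lemmas turn three such singularities into conditions on \(F\).
In each proof the coordinates are centered at the point in question.

\begin{lemma}[No cusps]\label{lem:cusp}
Suppose that, at a point of \(M\), we have
\(B_\eta(v,v)=B_\eta(v,w)=0\) and \(B_\eta(w,w)\ne0\). Then
\begin{enumerate}
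\item[(a)] \(C_\eta(v,v,v)=0\);
\item[(b)] \(B(v,v)=0\) or \(B_\eta(v,\cdot)=0\).
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume \(v\ne0\), so that \(v,w\) are independent. For any linear
map \(L:\R^c\to\R^m\), let
\[
\Lambda=\{(x,y):x-Ly\in\spn(v,w),\ \eta(y)=0\}.
\]
Near \(0\), the equation \(x-LF(x)=tv+sw\) has the solution
\[
x=tv+sw+\tfrac12LB(tv+sw,tv+sw)+O(|t|^3+|s|^3).
\]
In the parameters \((t,s)\), the section \(M\cap\Lambda\) is the zero set
of
\[
\eta(F(x))=\tfrac12B_\eta(w,w)s^2+at^3+o(s^2+|t|^3),
\]
where
\[
6a=C_\eta(v,v,v)+3B_\eta\bigl(v,LB(v,v)\bigr).
\]
Suppose \(a\ne0\). After rescaling \(\eta\) and \(v\), the equation reads
\(s^2-t^3+o(s^2+|t|^3)=0\). It has small solutions for every small
\(t>0\), and all its small nonzero solutions satisfy \(t>0\) and
\(s^2\sim t^3\). So \(0\) is not isolated in \(M\cap\Lambda\), and near
\(0\) on this set the linear function \(t\) is at least a positive
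multiple of \(\norm z\).

Put \(q=t+R\norm z^2\). The set \(\{q\le0\}\subset\Lambda\) shrinks to
\(0\) as \(R\to\infty\), so \(q\ge0\) on \(S\cap\Lambda\) for large \(R\).
But \(q\) is not \(O(\norm x^2)\) on \(M\cap\Lambda\), contrary to
\eqref{eq:sigma}. Hence \(a=0\) for every \(L\). Taking \(L=0\) gives (a),
and varying \(L\) gives (b).
\end{proof}

\begin{lemma}[No harmonic triple points]\label{lem:triple}
Let \(\Pi\subseteq\R^m\) be a plane with a complex linear coordinate
\(\zeta\). Suppose that, at a point of \(M\), \(\re\zeta^2\in W|_\Pi\).
Then no \(\eta\) satisfies \(B_\eta=0\) and \(C_\eta|_\Pi=\re\zeta^3\)
there.
\end{lemma}

\begin{proof}
Otherwise take \(\Lambda=\{x\in\Pi,\ \eta(y)=0\}\). The equation of
\(M\cap\Lambda\) is \(\re\zeta^3+O(|\zeta|^4)=0\). Its limiting directions
at \(0\) are the three lines with arguments \(\pi/6\), \(\pi/2\), and
\(5\pi/6\). On unit vectors of these lines, the form
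\[
\sigma_0=|\zeta|^2-\tfrac32\re\zeta^2
\]
takes the values \(1/4\), \(5/2\), and \(1/4\). Choose a covector
\(\lambda\) with \(\lambda(F(x))=\re\zeta^2+O(|\zeta|^3)\) on \(\Pi\), and
put
\[
q=|\zeta|^2-\tfrac32\lambda(y)+R\norm y^2.
\]
This polynomial is strictly convex on \(\Lambda\). It is nonnegative on a
neighborhood of \(0\) in \(M\cap\Lambda\) that does not depend on \(R>0\),
and \(\{q\le0\}\) shrinks to \(0\) as \(R\to\infty\). Thus
\eqref{eq:sigma} holds for large \(R\). The forms \(\sigma\) and
\(\sigma_0\) agree on three lines, hence on \(\Pi\). This is impossible,
because \(\sigma_0(1)=-1/2\).
\end{proof}

\begin{lemma}[No real tacnodes]\label{lem:tacnode}
Let \(l\) be a nowhere vanishing analytic field of covectors on \(U\) such
that \(B\) vanishes on \(\ker l\times\ker l\) everywhere. At any point
where \(l^2\in W\), we have \((\partial_ul)(u)=0\) for all
\(u\in\ker l\).
\end{lemma}

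\begin{proof}
Suppose \((\partial_ul)(u)\ne0\). Let \(\Pi\) be a plane containing \(u\)
and not contained in \(\ker l\). Choose analytic coordinates
\(x(\tau,\rho)\) on \(\Pi\) near \(0\) with \(l(x_\tau)=0\) identically
and \(x_\tau(0)=u\). Then \(l(x_{\tau\tau})=-(\partial_ul)(u)\ne0\) at
\(0\), so
\[
x_{\tau\tau}=ax_\tau+bx_\rho,\qquad b_0:=b(0)\ne0,
\]
for analytic functions \(a,b\). Since \(B(x_\tau,x_\tau)=0\), the map
\(F(x(\tau,\rho))\) satisfies the same differential equation.

As \(l^2\in W\), we can choose \(\eta\) so that
\(f=\eta(F(x(\tau,\rho)))\) has second-order Taylor polynomial \(\rho^2\).
Give \(\tau\) weight \(1\) and \(\rho\) weight \(2\). The part \(f_*\) of
\(f\) of lowest weight solves the heat equation
\(\partial_\tau^2f_*=b_0\partial_\rho f_*\). The weighted homogeneous
solutions of weight at most \(4\) are the multiples of
\[
1,\quad \tau,\quad \rho+\tfrac12b_0\tau^2,\quad
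\tau\rho+\tfrac16b_0\tau^3,\quad
\rho^2+b_0\tau^2\rho+\tfrac1{12}b_0^2\tau^4.
\]
The Taylor polynomial of \(f\) forces \(f_*\) to be the last of these.
The equation \(\kappa^2+b_0\kappa+b_0^2/12=0\) has two distinct real roots
\(\kappa_\pm\). Substituting \(\rho=\kappa\tau^2\) and applying the
implicit function theorem gives two arcs
\(\rho=\kappa_\pm\tau^2+O(\tau^3)\) on which \(f=0\). By Weierstrass
preparation in \(\rho\), there are no other zeros near \(0\).

These arcs form \(M\cap\Lambda\) near \(0\), where
\(\Lambda=\{x\in\Pi,\ \eta(y)=0\}\). Let \(l_0\) be the value of \(l\) at
\(0\). On the two arcs, \(l_0(x)=\gamma_\pm\tau^2+O(\tau^3)\), with
\[
\gamma_+-\gamma_-=(\kappa_+-\kappa_-)\,l_0(x_\rho(0))\ne0.
\]
For large \(R\), the polynomial \(q=l_0(x)+R\norm z^2\) is therefore
nonnegative on \(S\cap\Lambda\), and \(q/\tau^2\) has different limits on
the two arcs. By \eqref{eq:sigma}, both limits equal \(\sigma(u)\), a
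contradiction.
\end{proof}

\subsection{The second fundamental form and completion of the proof}

\begin{lemma}[Possible second fundamental forms]\label{lem:forms}
Suppose that \(c\ge2\) and \(r\ge3\), or that \(c\ge3\) and \(r=2\). After
shrinking \(U\), one of the following holds:
\begin{enumerate}
\item[(a)] \(d\ge2\), and at every point the forms in \(W\) have a common
real linear factor;
\item[(b)] \(r=2\) and \(c=d=3\).
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:third} gives \(d\ge2\). Fix a point of \(M\).

\emph{Step 1: Every form in \(W\) has rank at most two.}
The set \(W\setminus\{0\}\) is connected. Its positive and negative
semidefinite parts are disjoint, closed, and interchanged by a sign
change. Hence the indefinite forms make up a nonempty open subset of
\(W\). If some form had rank at least three, so would some indefinite
\(B_\eta\). Let \(v\) be a real null vector of \(B_\eta\) outside its
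kernel. A form of rank at least three does not vanish on a hyperplane, so
there is a \(w\) with \(B_\eta(v,w)=0\ne B_\eta(w,w)\).
Lemma~\ref{lem:cusp}(b) gives \(B(v,v)=0\). Such vectors \(v\) are Zariski
dense in the irreducible quadric \(B_\eta=0\). Thus \(W=\R B_\eta\),
contradicting \(d\ge2\).

\emph{Step 2: The case \(r\ge3\).}
Since \(d\ge2\), some \(Q\in W\) has rank two. In suitable coordinates,
\(Q\) and an arbitrary \(Q'\in W\) have matrices
\[
Q=\begin{pmatrix}J&0\\0&0\end{pmatrix},\qquad
Q'=\begin{pmatrix}A&E\\E\T&D\end{pmatrix},
\]
with \(J\) invertible of order two. By Step~1, the Schur complement in
\(Q+tQ'\) vanishes for small \(t\). This gives
\begin{equation}\label{eq:schur}
D=0,\qquad E\T(J+tA)^{-1}E=0.
\end{equation}
As \(r\ge3\), some \(Q'\) has \(E\ne0\). Then \(J\) is indefinite, and we
may take \(Q=x_1x_2\). At \(t=0\), \eqref{eq:schur} says that one of the
two rows of \(E\) vanishes. A vector space is not a union of two proper
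subspaces, so we may assume that the second row vanishes for every \(Q'\).
If \(E\ne0\), \eqref{eq:schur} now gives \(((J+tA)^{-1})_{11}=0\), that
is, \(A_{22}=0\). Thus \(x_1\) divides a dense set of forms in \(W\), and
hence all of them.

\emph{Step 3: The case \(r=d=2\).}
Here \(W\) is a pencil of binary forms. Classifying its annihilator by
rank and signature gives, with \(\zeta=x_1+ix_2\), the three normal forms
\[
\spn(x_1^2,x_2^2),\qquad \spn(\re\zeta^2,\im\zeta^2),\qquad
\spn(x_1^2,x_1x_2).
\]
Since \(c\ge3\), Lemma~\ref{lem:third} supplies \(\eta\) with \(B_\eta=0\)
and a nonzero cubic \(C_\eta\) whose partial derivatives lie in \(W\).
This cubic depends only on \(x_1,x_2\).

In the first case, \(C_\eta=a_1x_1^3+a_2x_2^3\), say with \(a_1\ne0\).
Choose \(\eta'\) with \(B_{\eta'}=x_2^2\). Lemma~\ref{lem:cusp}(a),
applied to both \(\eta'\) and \(\eta'+\eta\) with \(v=e_1\) and \(w=e_2\),
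gives \(a_1=0\), a contradiction. In the second case, \(C_\eta\) is
harmonic. After multiplying \(\zeta\) by a complex constant it equals
\(\re\zeta^3\), contrary to Lemma~\ref{lem:triple}. Only the third case
remains, and (a) holds.

\emph{Step 4: The case \(r=2\), \(d=3\).}
Now \(W\) contains all quadratic forms in \(x_1,x_2\). If \(c>3\), take
\(\eta\) from Lemma~\ref{lem:third} and \(v\) with \(C_\eta(v,v,v)\ne0\).
Choose a nonzero linear form \(l(x_1,x_2)\) with \(l(v)=0\), and \(\eta'\)
with \(B_{\eta'}=l^2\). Lemma~\ref{lem:cusp}(a) for \(\eta'\) and
\(\eta'+\eta\) again gives a contradiction. So (b) holds.
\end{proof}

\begin{lemma}[Scrolls]\label{lem:scroll}
In case \textup{(a)} of Lemma~\ref{lem:forms}, \(X\) is a scroll.
\end{lemma}

\begin{proof}
After shrinking \(U\), write
\[
B(u,v)=l(u)\beta(v)+l(v)\beta(u),
\]
where the covector \(l\ne0\) and the linear map \(\beta:\R^m\to\R^c\) are
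analytic in \(x\). The rank of \(\beta\) is \(d\ge2\), so \(\beta\) is
nonzero on \(H=\ker l\). For \(u,w\in H\), put
\(\alpha(w,u)=(\partial_wl)(u)\). Differentiation gives
\[
C(w,u,v)=\alpha(w,u)\beta(v)+\alpha(w,v)\beta(u)\qquad(u,v,w\in H).
\]
The symmetry \(C(w,u,u)=C(u,w,u)\) becomes
\begin{equation}\label{eq:codazzi}
\bigl(2\alpha(w,u)-\alpha(u,w)\bigr)\beta(u)=\alpha(u,u)\beta(w).
\end{equation}
We claim that \(\alpha(u,u)=0\) on \(H\). If \(l^2\in W\), this is
Lemma~\ref{lem:tacnode}. Otherwise \(\beta|_H\) has rank \(d\ge2\). For
general \(u\) we can then choose \(w\) with \(\beta(u),\beta(w)\)
independent, and \eqref{eq:codazzi} proves the claim.

It follows from \eqref{eq:codazzi} that \(\alpha(u,w)=2\alpha(w,u)\) for
general, and hence all, \(u,w\in H\). Interchanging \(u\) and \(w\) gives
\(\alpha=0\). Thus \(\partial_wu\) lies in \(H\) whenever the vector
fields \(u,w\) do. The distribution \(H\) is therefore integrable, and its
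leaves are open subsets of affine hyperplanes. On each leaf \(F\) is
affine, because \(B\) vanishes on \(H\times H\). So \(X\) contains
infinitely many \((m-1)\)-planes.
\end{proof}

Step~1 below is essentially Segre's characterization of the Veronese
surface \cite{Segre}; we include the short argument.

\begin{lemma}[Veronese cones]\label{lem:veronese}
In case \textup{(b)} of Lemma~\ref{lem:forms}, \(X\) is a cone over the
Veronese surface.
\end{lemma}

\begin{proof}
\emph{Step 1: Surfaces.}
Let \(m=2\), and view affine functions on \(\R^5\) as functions of
\(x\in U\). Since \(c=d=3\), such a function is uniquely determined by its
derivatives of order at most two at any one point, and these can be
prescribed freely. Put \(l=(\cos\theta,\sin\theta)\) and
\(v=(-\sin\theta,\cos\theta)\T\). Let \(f=f_{x,\theta}\) be determined by
\begin{equation}\label{eq:jet}
f(x)=0,\qquad Df(x)=0,\qquad D^2f(x)=l\otimes l.
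\end{equation}
Lemma~\ref{lem:cusp}(a) gives \(D^3f(x)(v,v,v)=0\). Hence
\(D^3f(x)(v,\cdot,\cdot)=l\otimes\mu+\mu\otimes l\) for a covector \(\mu\)
analytic in \((x,\theta)\). Consider the differential equation
\[
\dot x=v,\qquad\dot\theta=\mu(v).
\]
Along a solution, \(\dot l-\mu\) vanishes on \(v\), so it is a multiple of
\(l\). Let \(\dot f\) be the derivative of \(f_{x(\tau),\theta(\tau)}\) in
the space of affine functions. Differentiating \eqref{eq:jet} yields
\[
\dot f(x)=0,\qquad D\dot f(x)=0,\qquad
D^2\dot f(x)=l\otimes(\dot l-\mu)+(\dot l-\mu)\otimes l.
\]
Thus \(\dot f\) is a multiple of \(f\). The hyperplane \(f=0\) is constant
along the solution, and it is tangent to \(M\) over every \(x(\tau)\).

Since \(x(\tau)=x(0)+\tau v(\theta(0))+O(\tau^2)\), the pairs
\((x(0),x(\tau))\) fill a set with nonempty interior in \(U\times U\). So
the tangent planes at two general points of \(X\) lie in a hyperplane. A
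cone over a curve has \(r\le1\), so (F3) shows that \(X\) is the Veronese
surface.

\emph{Step 2: Higher dimensions.}
Center the coordinates at a point of \(M\), and let \(\Pi\) be a plane
complementary to the kernel of \(B\). The section of \(M\) by
\(\Pi\times\R^3\) is transversal and has \(d=3\). Both properties persist
for nearby real \(5\)-planes \(\Lambda\). By Bertini's theorem, we may
choose such a \(\Lambda\) so that \(X\cap\Lambda\) is an irreducible
nondegenerate surface of degree \(\deg X\). The set \(S\cap\Lambda\) is
modeled on this surface. Its hull is an exposed face of \(K(S)\), hence
representable. By Step~1, \(\deg X=4=c+1\). A general surface section of a
scroll contains lines, and the Veronese surface does not. The lemma now
follows from (F2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:positive} gives (iii)\(\Rightarrow\)(i), and
(i)\(\Rightarrow\)(ii) is immediate. Assume (ii). If \(r\le1\), then \(X\)
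is a scroll by (F1). Otherwise Lemma~\ref{lem:forms} applies, and
Lemmas~\ref{lem:scroll} and~\ref{lem:veronese} give (iii).
\end{proof}

\section{Proof of Theorem~\ref{thm:hyp}}

We keep the setting of Section~\ref{sec:sections}, now with \(c=1\). Thus
\(B\) is a quadratic form and \(C\) is a cubic form.

\subsection{Indefinite hypersurfaces}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}\textup{(a)}]
We may assume that \(B\) is indefinite of rank \(r\ge3\) throughout \(U\).
As in Step~1 of Lemma~\ref{lem:forms}, Lemma~\ref{lem:cusp} applies to
every real null vector of \(B\) outside its kernel. By part (a) of that
lemma, \(C\) vanishes on a Zariski dense subset of the irreducible quadric
\(B=0\). Hence
\[
C(v,v,v)=\omega(v)B(v,v)
\]
for a covector \(\omega\) analytic in \(x\). Along a line \(x+\tau v\),
the function \(g(\tau)=B(v,v)\) satisfies \(g'=\omega(v)g\). If
\(g(0)=0\), then \(g\) vanishes identically, so \(F\) is affine on the
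line. Thus every real null direction at a point of \(M\) is the direction
of a line in \(X\).

Take a plane \(\Pi\) on which \(B\) is indefinite at some point, and a
general real \(3\)-plane close to \(\Pi\times\R\) in centered coordinates.
It cuts \(X\) in an irreducible surface of degree \(\deg X\). This surface
contains two lines through each point of an open piece of its real locus.
By (F4), \(\deg X=2\).
\end{proof}

\subsection{Smooth hypersurfaces}

When \(B\) is definite, we show that \(C\) restricts to a prescribed cubic
on a suitable subspace. We then use a rescaling argument of the kind
introduced in \cite{Sch,Fawzi}. The subspace comes from the real case of
Birch's theorem.

\begin{theorem*}[Birch \cite{Birch}; see also \cite{AH}]
For every \(k\) there is an integer \(n(k)\) such that every real cubic
form in at least \(n(k)\) variables vanishes on a real subspace of
dimension \(k\).
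\end{theorem*}

We take \(m_0=n(119)\), with no attempt at optimization.

\begin{lemma}[Prescribed cubic terms]\label{lem:universal}
Let \(X\) be a smooth hypersurface of degree \(e\ge3\) and dimension
\(m\ge m_0\), with \(B\) positive definite on \(U\). There is a point of
\(M\) at which the following holds. For every cubic form \(\Gamma\) on
\(\R^{14}\) and all small \(s>0\), there are linear maps
\(\iota_s:\R^{14}\to\R^m\) with
\[
\tfrac16C\circ\iota_s=s\Gamma,\qquad
\tfrac12B\circ\iota_s\to\norm{\cdot}^2\quad(s\to0).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Choice of the point.}
We claim that at some point of \(U\) the system
\begin{equation}\label{eq:base}
B(v,v)=0,\qquad C(v,v,\cdot)=0
\end{equation}
has no nonzero complex solution. Otherwise, after shrinking \(U\), it has
an analytic solution \(v:U\to\C^m\setminus\{0\}\). If
\(D^kF(v,\dots,v,\cdot)=0\) identically, then differentiating
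\(D^kF(v,\dots,v)=0\) gives \(D^{k+1}F(v,\dots,v,\cdot)=0\). By induction,
this identity holds for every \(k\ge3\). For fixed \(x\) and small complex
\(\tau\), it follows that
\[
F(x+\tau v)=F(x)+\tau DF(x)v,\qquad
DF(x+\tau v)=DF(x)+\tau B(v,\cdot).
\]
So \(X\) contains a complex line. In centered coordinates, the tangent
hyperplanes along it are \(y=\tau B(v,x)\), so the Gauss map has degree
one on this line. But \(X\) is smooth, so its Gauss map is given by forms
of degree \(e-1\) without common zeros. Hence \(e=2\), a contradiction.
Fix a point as in the claim.

\emph{Step 2: A subspace on which \(C\) vanishes nondegenerately.}
Let \(E\subseteq\R^m\) be a subspace of dimension \(119\) on which \(C\)
vanishes. On its complexification \(E_\C\), consider the map
\(\Psi(v)=C(v,v,\cdot)\in(\C^m)^*\). By Step~1, the cone \(\Psi^{-1}(0)\)
meets the quadric \(B=0\) only at \(0\), so it has dimension at most one.
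Let \(Z\subseteq E_\C\) be the closed cone where \(D\Psi\) has rank at
most \(104\). Each component of \(Z\) contains \(0\) and has image of
dimension at most \(104\). The fiber dimension theorem gives
\(\dim Z\le105\). Consequently, the span of general vectors
\(v_1,\dots,v_{14}\in E\) meets \(Z\) only at \(0\).

For general \(v_1,\dots,v_{14}\), the \(105\) covectors
\(C(v_i,v_j,\cdot)\), \(i\le j\), are independent. If not, on an open set
of such tuples there is a nonzero symmetric matrix \((a_{ij})\), analytic
in the tuple, with \(\sum a_{ij}C(v_i,v_j,\cdot)=0\). Choose \(i\) with
\(v'=\sum_ja_{ij}v_j\ne0\). Differentiating in \(v_i\) in any direction
\(w\in E\) shows that \(C(v',w,\cdot)\) lies in the span of those \(105\)
covectors. This span has dimension at most \(104\), so \(v'\in Z\), a
contradiction.

\emph{Step 3: Perturbation.}
Let \(\iota_0\) map \(\R^{14}\) onto \(\spn(v_1,\dots,v_{14})\), with
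\(\frac12B\circ\iota_0=\norm{\cdot}^2\). Then \(C\circ\iota_0=0\). By
Step~2, every quadratic form on \(\R^{14}\) equals
\(C(\iota_0\xi,\iota_0\xi,n)\) for some \(n\in\R^m\). The differential of
\(\iota\mapsto C\circ\iota\) at \(\iota_0\) sends \(\iota'\) to
\(3C(\iota_0\xi,\iota_0\xi,\iota'\xi)\), so it maps onto the space of
cubic forms. The submersion theorem gives the maps \(\iota_s\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}\textup{(b)}]
Suppose \(\deg X\ge3\). Since \(r=m\), part (a) lets us assume that \(B\)
is definite on \(U\), and positive definite after changing the sign of
\(y\).

\emph{Step 1: A positive quartic that is not a sum of squares.}
By Hilbert's theorem, some nonnegative quartic form \(g(u)\) on \(\R^4\)
is not a sum of squares. The form \(\norm u^4\) is interior to the cone of
sums of squares. After scaling \(g\), we may therefore write
\(\norm u^4-g(u)=\norm{b(u)}^2\) with a homogeneous quadratic map
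\(b:\R^4\to\R^{10}\). For \(\xi=(u,w)\in\R^4\times\R^{10}\), put
\(\Gamma(\xi)=2w\T b(u)\). Then
\[
\norm\xi^4-\Gamma(\xi)+\norm w^2
=\norm{w-b(u)}^2+g(u)+2\norm u^2\norm w^2+\norm w^4\ge0.
\]
This polynomial is not a sum of squares, since substituting \(w=b(u)\)
gives a polynomial with lowest homogeneous part \(g\). The cone of sums of
squares of degree at most four is closed. Hence, for a small \(\delta>0\)
and every quadratic form \(Q\) close enough to \(\norm\xi^2\),
\[
f(\xi)=Q(\xi)^2-\Gamma(\xi)+\norm w^2+\delta
\]
is not a sum of squares and is bounded below by a positive multiple of
\(1+\norm\xi^4\).

\emph{Step 2: Transfer to \(S\).}
Center the coordinates at the point of Lemma~\ref{lem:universal}. Fix
\(s>0\) so small that \(Q=\frac12B\circ\iota_s\) is positive definite and
Step~1 applies. On \(\Lambda=\iota_s(\R^{14})\times\R\), with coordinates
\((\xi,y)\), the manifold \(M\) has the equation
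\[
y=Q(\xi)+s\Gamma(\xi)+O(\norm\xi^4).
\]
For \(\varepsilon>0\), define the strictly convex quadratic polynomial
\[
q_\varepsilon=\varepsilon^{-4}y^2
+s^{-1}\varepsilon^{-3}\bigl(Q(\xi)-y\bigr)
+\varepsilon^{-2}\norm w^2+\delta.
\]
At the point of \(M\cap\Lambda\) over \(\xi=\varepsilon\xi'\), we have
\begin{equation}\label{eq:rescale}
q_\varepsilon=f(\xi')+O\bigl((\norm\xi+\varepsilon)\norm{\xi'}^4\bigr).
\end{equation}
So, for small \(\varepsilon\), \(q_\varepsilon\) is positive on a fixed
neighborhood of \(0\) in \(M\cap\Lambda\). On the other hand,
\(q_\varepsilon\le0\) implies \(Q(\xi)\le y\le\varepsilon/s\), and this
region shrinks to \(0\). Thus \(q_\varepsilon\ge0\) on \(S\cap\Lambda\)
for small \(\varepsilon\). By Lemma~\ref{lem:sos}, it is a sum of squares
from \(V\) there.

\emph{Step 3: Passage to the limit.}
View the elements of \(V|_{M\cap\Lambda}\) as analytic germs in \(\xi\) at
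\(0\). Choose a basis \(h_j\) of this space of germs whose lowest
homogeneous parts \(h_j^0\), of degrees \(d_j\), are linearly independent.
The functions
\(h_j^\varepsilon(\xi')=\varepsilon^{-d_j}h_j(\varepsilon\xi')\) converge
uniformly to \(h_j^0\) on the unit ball. By Step~2, on this ball
\[
q_\varepsilon=(h^\varepsilon)\T G_\varepsilon h^\varepsilon,
\qquad G_\varepsilon\succeq0.
\]
The matrices \(\int h^\varepsilon(h^\varepsilon)\T\) converge to a
positive definite matrix, and \(\int q_\varepsilon\) is bounded by
\eqref{eq:rescale}. Hence the \(G_\varepsilon\) are bounded. A convergent
subsequence gives \(f=(h^0)\T G_0h^0\) with \(G_0\succeq0\), contradicting
Step~1.
\end{proof}

\subsection{Proofs of the corollaries}

The second fundamental form of a scroll vanishes on a complex hyperplane,
so every form in \(W\) has rank at most two. In particular, a hypersurface
scroll has \(r\le2\).

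\begin{proof}[Proof of Corollary~\ref{cor:smooth}]
Sufficiency is Lemma~\ref{lem:positive}. For necessity, \(\PP^N\) is a
scroll, and Theorem~\ref{thm:hyp}(b) covers \(c=1\). If \(c\ge2\), then
\(r=m\ge3\) and Theorem~\ref{thm:main} applies. Cones over the Veronese
surface have \(r=2\), so \(X\) is a scroll.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:compact}]
We may assume that \(S\) affinely spans \(\R^N\). Its Zariski closure
\(X\) is irreducible of dimension \(m=\dim S<N\), and \(S\) agrees with
\(X(\R)\) near a dense set of its points. The hull in the statement and
\(K(S)\) are bases of the same cone, so \(K(S)\) is representable.

At a point of \(S\) farthest from the origin, and at nearby points, \(W\)
contains a definite form. Hence \(r=m\ge3\), and \(X\) is neither a scroll
nor a cone over the Veronese surface. Theorem~\ref{thm:main} gives
\(c=1\). If the second fundamental form of \(S\) were indefinite
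somewhere, \(X\) would be a quadric by Theorem~\ref{thm:hyp}(a). This is
impossible, because on a quadric its signature is the same, up to sign, at
all smooth real points. So \(S\) is a compact connected hypersurface whose
second fundamental form is everywhere semidefinite. Such a hypersurface
bounds a convex body \cite{dCL}.
\end{proof}

\section{Conclusion}

In codimension at least three, allowing arbitrary semidefinite lifts adds
just one thing to the list of varieties of minimal degree: the rational
normal scrolls are replaced by all scrolls. For smooth varieties of large
dimension, the S-lemma and the matrix Fej\'er--Riesz theorem account for
every representable quadratic convex hull.

Two classes are not classified here. The first consists of the varieties
of Gauss rank two and codimension at most two, which include the Stiefel
variety of \cite{ZCX}. The second consists of the hypersurfaces with
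semidefinite second fundamental form that are singular or have dimension
below \(m_0\). In particular, we do not know whether the convex body in
Corollary~\ref{cor:compact} must be an ellipsoid.

\end{document}
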